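\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\del}{\partial}
\newcommand{\dba}{\overline{\partial}}
\newcommand{\dbinv}{\dba^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\Sc}{\mathbf{S}}
\newcommand{\Fo}{\mathbf{F}}
\newcommand{\Wo}{\mathbf{W}}
\newcommand{\Be}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}

\title{The Scattering Transform at Infinite Mass and Large Self-Similar Solutions of the Davey--Stewartson II Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\parbox{12cm}{\small {\bf Abstract:}
We construct a self-similar solution of the defocusing Davey--Stewartson II equation for every datum that is homogeneous of degree $-1$ and square integrable on the unit circle. No smallness or symmetry is required. We also obtain global solutions for all data in the critical Besov space $\dot B^0_{2,\infty}$.}
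\end{center}

\section{Introduction}

Fokas and Ablowitz \cite{FA} and Beals and Coifman \cite{BC} found that the defocusing Davey--Stewartson II equation
\begin{equation}\label{ds}
i\del_t q+2(\del^2+\dba^2)q+(g+\ol g)q=0,\qquad \dba g=-4\del |q|^2,
\end{equation}
is linearized by the scattering transform of a $\dba$-problem. Here $z\in\C$ and $\dba=(\del_x+i\del_y)/2$. Sung \cite{Sung} made the method rigorous for Schwartz data. Brown \cite{Brown} treated small data in $L^2$. Large data in weighted Sobolev spaces were studied by Perry \cite{Perry}, by Astala, Faraco and Rogers \cite{AFR}, and by Brown, Ott and Perry \cite{BOP}. Nachman, Regev and Tataru \cite{NRT} then extended the transform to all of $L^2$ and proved global well-posedness there. Their estimates depend on the mass $\|q\|_{L^2}^2$.

Equation \eqref{ds} is invariant under $q\mapsto q_\lambda(t,z)=\lambda q(\lambda^2t,\lambda z)$. A solution fixed by these dilations is called self-similar. Its datum has the form
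\begin{equation}\label{hom}
q_\Omega(z)=|z|^{-1}\Omega(z/|z|),
\end{equation}
whose mass diverges both at the origin and at infinity. We study whether every such datum, however large, gives rise to a self-similar solution.

For the Navier--Stokes equations the corresponding question was answered by Jia and \v{S}ver\'ak \cite{JS}. For equations of Schr\"odinger type in the plane, the results we know with prescribed homogeneous data require smallness. They go back to Cazenave and Weissler \cite{CW}. Planchon \cite{Planchon} solved the cubic Schr\"odinger equation for small data in $\dot B^0_{2,\infty}$, and Barros and Pastor \cite{BP} treated small data for nonlocal equations of Davey--Stewartson type. Radial profiles of the Schr\"odinger equation can be studied through an ordinary differential equation \cite{KW}, but \eqref{ds} is not rotation invariant. We answer the question for \eqref{ds} by estimating the scattering transform in terms of the mass on a single dyadic annulus.

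We use the normalization of \cite{NRT,PerryNotes}. Put $e_k(z)=\exp(i(zk+\ol{zk}))$. For a Schwartz function $q$, let $m_\pm(\cdot,k)$ be the solutions of
\begin{equation}\label{jost}
\dba m_\pm=\pm e_{-k}\,q\,\ol{m_\pm},\qquad m_\pm\to1\ \text{ as } |z|\to\infty .
\end{equation}
The scattering transform and its linearization are
$$
\Sc q(k)=-\frac{i}{\pi}\int e_k\,\ol q\ \frac{m_++m_-}{2},\qquad
\Fo q(k)=-\frac{i}{\pi}\int e_k\,\ol q .
$$
Integrals over $\C$ are taken with respect to area. The map $\Fo$ is an antilinear Fourier transform, isometric on $L^2$. Define
$$
\|f\|_H=\sup_{R>0}\|f\|_{L^2(R<|z|<2R)},\qquad
\Wo f(k)=\Big(\int\frac{|f(\xi)|^{4/3}}{|\xi-k|^{4/3}}\,d\xi\Big)^{3/4}.
$$
Our results on the transform are the following two theorems.

\begin{theorem}[Bounded mass on frequency annuli]\label{freq}
If $q$ is a Schwartz function and $N=\|\Fo q\|_H$, then
$$\|\Sc q\|_H\le CN(1+N)^8 .$$
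\end{theorem}

\begin{theorem}[Bounded mass on spatial annuli]\label{space}
If $q$ is a Schwartz function and $N=\|q\|_H$, then for every $k\in\C$,
\begin{equation}\label{pointwise}
|\Sc q(k)-\Fo q(k)|\le CN(1+N)\,\big(\Wo\Fo q(k)\big)^2 .
\end{equation}
Moreover, let $q_n$ be Schwartz functions that are bounded in $H$. Then the sequence $\Sc q_n(k)-\Fo q_n(k)$ converges at every point $k$ where
$$\Wo(\Fo q_n-\Fo q_l)(k)\to0\quad\text{as } n,l\to\infty .$$
\end{theorem}

Let $B$ be the space of tempered distributions $q$ with $\Fo q\in H$. This is the Besov space $\dot B^0_{2,\infty}$. Let $X=B\cap H$, so that $L^2\subset X\subset B$. Write $\langle z\rangle=(1+|z|^2)^{1/2}$, and let $\En$ be the Fr\'echet space of functions with
$$\int_{-T}^T\int|q|^3\langle z\rangle^{-3/2}\,dz\,dt<\infty\quad\text{for every } T .$$
Since $\langle z\rangle^{-3/2}$ is a Muckenhoupt $A_1$ weight, the Beurling transform $\Be=\del\dbinv$ is bounded on $L^{3/2}$ with this weight. For $q\in\En$ we can therefore set $g=-4\Be|q|^2$, and the nonlinear term of \eqref{ds} is integrable with the same weight, locally in time. By a \emph{global solution} we mean a $q\in\En\cap C(\R;\mathcal S')$ that satisfies \eqref{ds} in the sense of distributions.

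\begin{theorem}\label{main}
\begin{enumerate}
\item[(i)] Every $q_0\in B$ is the datum of a global solution. For $1\le r<4$ and every cylinder $Q_R=\{|t-t_0|<R^2,\ |z-z_0|<R\}$, this solution satisfies
\begin{equation}\label{morrey}
\int_{Q_R}|q|^r\le C(r,\|q_0\|_B)\,R^{4-r}.
\end{equation}
\item[(ii)] The solution map on Schwartz data has exactly one extension $\Phi:X\to\En$ with the following property: if $q_{0,n}$ is bounded in $X$, $q_0\in X$, and $\Fo q_{0,n}\to\Fo q_0$ locally in measure, then $\Phi q_{0,n}\to\Phi q_0$ in $\En$. Each $\Phi q_0$ is a global solution as in (i), and on $L^2$ the map $\Phi$ is the flow of \cite{NRT}.
\item[(iii)] For every $\Omega\in L^2(S^1)$ the datum \eqref{hom} belongs to $X$, and $\Phi q_\Omega$ is self-similar:
$$\Phi q_\Omega(t,z)=|t|^{-1/2}\,U_\pm\big(|t|^{-1/2}z\big),\qquad \pm t>0,$$
with $U_\pm\in L^r_{loc}$ for all $r<4$. If $q_0\in L^2_{loc}$ and $q_0-q_\Omega\in L^2(|z|>1)$, then $q_0\in X$ and $(\Phi q_0)_\lambda\to\Phi q_\Omega$ in $\En$ as $\lambda\to\infty$.
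\end{enumerate}
\end{theorem}

Thus the self-similar solution does not depend on how its datum is regularized within bounded sets of $X$. It also describes the long time behavior of the solutions whose data have the same tail. We do not claim uniqueness among all distributional solutions.

The main obstacle is that the Liouville theorem on which the $L^2$ theory rests is false in $H$. For example,
\begin{equation}\label{example}
m=\frac{\ol z}{|z|\langle z\rangle}\in L^4\cap L^\infty\quad\text{solves}\quad \dba m=p\,\ol m,\qquad p=\frac1{2z\langle z\rangle^2}\in H .
\end{equation}
We therefore never invert the linear operator in \eqref{jost}. We work with the logarithms of its solutions, and prove that these are unique by an argument with winding numbers.

The use of logarithms comes from the similarity principle of Bers and Vekua \cite{Vekua}, which Brown and Uhlmann \cite{BU} applied to $L^2$ coefficients. The idea of estimating $\Sc q$ pointwise through $\dbinv(e_{-k}q)$, and then applying that estimate to the free evolution, is taken from \cite{NRT}. So is the use of Besov norms of negative order for the potential.

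\section{Proof of Theorems \ref{freq} and \ref{space}}

Let $A_j=\{2^j\le|z|<2^{j+1}\}$ for $j\in\mathbb Z$. We write $\ell^aL^r$ for the space normed by the $\ell^a$ norm of the sequence $\|f\|_{L^r(A_j)}$. Up to equivalence of norms, $H=\ell^\infty L^2$. We also use
$$Z=\ell^2L^4\subset L^4,\qquad Z'=\ell^2L^{4/3},$$
which are dual to each other. By H\"older's inequality, $\|f_1f_2\|_{Z'}\le\|f_1\|_H\|f_2\|_Z$, and for every disc $D_R$ of radius $R$,
\begin{equation}\label{local}
\|f\|_{L^r(D_R)}\le C_rR^{2/r-1}\|f\|_H,\qquad 1\le r<2 .
\end{equation}
By Poincar\'e's inequality, if $\nabla f\in H$ then the mean of $|f|$ over $A_j$ is $O(1+|j|)$. We call this \emph{logarithmic growth}.

\begin{lemma}\label{linear}
\begin{enumerate}
\item[(a)] Let $1<r<\infty$. An operator bounded on $L^r$ whose kernel is $O(|z-\zeta|^{-2})$ is bounded on $\ell^aL^r$ for $1\le a\le\infty$. In particular $\Be$ is bounded on $H$ and on $Z'$. The Cauchy transform $\dbinv$ is bounded from $Z'$ to $Z$.
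\item[(b)] For $\varphi\in H$ there is $\sigma\in W^{1,1}_{loc}(\C)$ with $\dba\sigma=\varphi$ and $\|\nabla\sigma\|_H\le C\|\varphi\|_H$.
\item[(c)] $\|G\|_Z\le C\|\Fo G\|_{L^{4/3}}$.
\item[(d)] Let $G\in Z$ and $p=\dba G\in H$. Let $\Theta$ be bounded with $\nabla\Theta\in H$. Then $\dba\psi=\Theta p$ has a unique solution in $L^4$, and
$$\|\psi\|_Z\le C\big(\|\Theta\|_{L^\infty}+\|\nabla\Theta\|_H\big)\|G\|_Z .$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the block of the operator that maps functions on $A_j$ to functions on $A_i$. For $|i-j|\le1$ it is bounded by assumption, or by the Hardy--Littlewood--Sobolev inequality in the case of $\dbinv$. For $|i-j|>1$, H\"older's inequality bounds its norm in the two cases by
$$C\,2^{2i/r+2j/r'-2\max(i,j)}\qquad\text{and}\qquad C\,2^{i/2+j/2-\max(i,j)} .$$
Both decay geometrically in $|i-j|$, so the blocks can be summed.

(b) Integrate $\varphi$ against $\pi^{-1}\big((z-\zeta)^{-1}+\zeta^{-1}1_{|\zeta|>1}\big)$. The integral converges by \eqref{local}, and $\del\sigma=\Be\varphi$.

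(c) This is Kellogg's form of the Hausdorff--Young inequality \cite{Kellogg}. The norm $\|G\|_{L^4(A_j)}$ is bounded by the $L^{4/3}$ norm of a smooth Littlewood--Paley piece of $\Fo G$. Since $4/3\le2$, Minkowski's inequality bounds the $\ell^2$ sum of these norms by the $L^{4/3}$ norm of the square function.

(d) Take $\psi=\Theta G-\dbinv(G\,\dba\Theta)$ and apply (a). The product rule is valid because $G\in L^4$ and $p,\nabla\Theta\in L^{3/2}_{loc}$. Uniqueness holds because an entire function in $L^4$ vanishes.
\end{proof}

Now fix a Schwartz function $q$ and a point $k$, and set
$$p=e_{-k}q,\qquad G=\dbinv p .$$
Then $|\Fo G(\xi)|=|\Fo q(\xi+k)|/|\xi|$, so Lemma \ref{linear}(c) gives
\begin{equation}\label{GZ}
\|G\|_Z\le C\,\Wo\Fo q(k).
\end{equation}
We pass from the two scalar equations \eqref{jost} to a first order system in the usual way; see \cite{Tamasan,NRT}. The smooth functions $m_1=(m_++m_-)/2$ and $m_2=(m_+-m_-)/2$ satisfy
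$$\dba m_1=p\,\ol{m_2},\qquad \dba m_2=p\,\ol{m_1}.$$

\begin{lemma}\label{quotient}
We have $|m_2|<|m_1|$ everywhere. Define
$$w=m_2/m_1,\qquad V=\ol{m_1}/m_1,\qquad K=V(1-|w|^2).$$
Then $m_\pm=e^{f_\pm}$ and $m_1=e^h$, where
\begin{equation}\label{system}
f_\pm=\pm\dbinv\big(p\,e^{-2i\im f_\pm}\big),\qquad h=\dbinv(pV\ol w),\qquad w=\dbinv(pK).
\end{equation}
Furthermore,
\begin{equation}\label{remainder}
\Sc q(k)-\Fo q(k)=-\frac i\pi\,\ol I,\qquad I=\int p\,(K-1)=-\int G\,\dba K .
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\dba m=p\,\ol m$ and $m\to c\ne0$ at infinity. Put $\ol m/m=0$ at the zeros of $m$. Then $m\exp(-\dbinv(p\,\ol m/m))$ is entire and tends to $c$, so it equals $c$. In particular $m$ has no zeros. Applied to $\pm p$, this gives the formula for $f_\pm$.

The same argument applies to $\cos\theta\,m_++i\sin\theta\,m_-=e^{i\theta}m_1+e^{-i\theta}m_2$ for every real $\theta$. Hence $|m_1|\neq|m_2|$ everywhere, and the limits at infinity show that $|m_2|<|m_1|$. Differentiation gives $\dba m_1=pV\ol w\,m_1$ and $\dba w=pK$. Liouville's theorem then yields the rest of \eqref{system}.

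The functions $\pi zm_2$ and $\pi zw$ have the same limit at infinity, so $\int p\,\ol{m_1}=\int pK$. This proves the first formula for $I$. Both $G$ and $K-1$ are $O(1/|z|)$, so we may integrate by parts to get the second.
\end{proof}

The factors that multiply $p$ in \eqref{system} are bounded by one, whatever the size of $q$. Both theorems depend on this fact.

\begin{proof}[Proof of Theorem \ref{freq}]
We use the homogeneous Besov spaces
$$P=\dot B^{-1/5}_{5/2,\infty},\quad E=\dot B^{4/5}_{5/2,\infty},\quad Y=\dot B^{3/10}_{5/2,2},\quad Y^*=\dot B^{-3/10}_{5/3,2};$$
see \cite[Chapter 2]{BCD} for their basic properties. The functions $G$, $h$ and $w$ are Cauchy transforms of Schwartz functions, so all the norms below are finite.

We need two product estimates. For $5/2\le b<\infty$, $|\alpha|<2/b$ and $1\le l\le\infty$,
\begin{align}
\|a\varphi\|_{\dot B^\alpha_{5/2,l}}&\le C\big(\|a\|_{L^\infty}+\|a\|_{\dot B^{2/b}_{b,\infty}}\big)\|\varphi\|_{\dot B^\alpha_{5/2,l}},\label{mult}\\
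\Big|\int\varphi\,y_1y_2\Big|&\le C\|\varphi\|_P\|y_1\|_Y\|y_2\|_Y .\label{tri}
\end{align}
For \eqref{mult} use Bony's decomposition. The terms in which $a$ has the lower frequency are controlled by $\|a\|_{L^\infty}$. In the other terms, put the piece of $a$ at frequency $2^j$ in $L^b$ and use Bernstein's inequality at the lower frequency $2^i$. This gives the summable factor $2^{(i-j)(2/b-\alpha)}$ when $2^i$ is the frequency of $\varphi$, and $2^{(i-j)(2/b+\alpha)}$ when it is the frequency of the output.

In \eqref{tri} the two highest frequencies are comparable, say to $2^j$. Put those two pieces in $L^{5/2}$ and the third, at frequency $2^i$, in $L^5$. Bernstein's inequality gives the factor $2^{3(i-j)/5}$ if the third piece comes from $\varphi$, and $2^{(i-j)/10}$ otherwise. The Cauchy--Schwarz and Young inequalities then sum the series.

By \eqref{local} with $r=5/3$ and the Hausdorff--Young inequality, $\|p\|_P\le CN$ uniformly in $k$. Put $M=\|h\|_E+\|w\|_E$. For $b>2$,
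$$\|a\|_{\dot B^{2/b}_{b,\infty}}\simeq\sup_{y\ne0}|y|^{-2/b}\|a(\cdot+y)-a\|_{L^b}.$$
Each of $V=e^{-2i\im h}$, $V\ol w$ and $K$ is bounded by one and is a Lipschitz function of $(h,w)$. Its norm is therefore at most $CM$ in $E$, and at most $CM^{1/2}$ in $\dot B^{2/5}_{5,\infty}$. From \eqref{system} and \eqref{mult} with $b=5$ we get
$$M\le C\big(\|pV\ol w\|_P+\|pK\|_P\big)\le CN(1+M^{1/2}).$$
Hence $1+M\le C(1+N)^2$.

Next apply \eqref{mult} with $b=5/2$ and $\alpha=-7/10$, $3/10$ and $-1/5$. This gives
$$\|w\|_Y+\|VG\|_Y\le C(1+M)\|G\|_Y,\qquad \|pV\|_P\le C(1+M)N .$$
By \eqref{tri} and duality, $\|\nabla h\|_{Y^*}\le C\|pV\ol w\|_{Y^*}\le C\|pV\|_P\|w\|_Y$. Since $K-1=(V-1)-V|w|^2$,
$$I=-\int VG\,\dba(\ol h-h)-\int pV|w|^2 ,$$
and we conclude that
\begin{equation}\label{IY}
|I|\le CN(1+N)^6\|G\|_Y^2 .
\end{equation}

It remains to integrate in $k$. The Hausdorff--Young inequality and the inclusion $\ell^{5/3}\subset\ell^2$ give
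$$\|G\|_Y^2\le CJ(k)^{6/5},\qquad J(k)=\int\frac{|\Fo q(\xi)|^{5/3}}{|\xi-k|^{7/6}}\,d\xi .$$
Let $R<|k|<2R$. By the Hardy--Littlewood--Sobolev inequality, the part of $J$ coming from $R/2<|\xi|<4R$ has $L^{12/5}$ norm at most $CN^{5/3}$. By \eqref{local}, the rest is pointwise at most $CN^{5/3}R^{-5/6}$. Thus $\|J^{6/5}\|_H\le CN^2$, and the theorem follows from \eqref{remainder} and \eqref{IY}.
\end{proof}

The convergence statement in Theorem \ref{space} requires a replacement for Liouville's theorem. In example \eqref{example} the solution winds once around zero in the negative direction near the singularity. The next lemma excludes such winding when the right-hand side is controlled by the imaginary part alone.

\begin{lemma}\label{winding}
Let $d\in L^4$ satisfy $\nabla d\in H$ and $|\dba d|\le b\,|\im d|$, where $0\le b\in H$. Then for almost every real $c$ there is $\psi_c\in W^{1,1}_{loc}(\C)$ such that
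$$d-c=e^{\psi_c},\qquad \dba\psi_c=\frac{\dba d}{d-c},\qquad \|\nabla\psi_c\|_H\le C\|b\|_H .$$
\end{lemma}

\begin{proof}
Write $d=u+iv$ and $z=e^{\rho+i\theta}$.

\emph{Step 1: the winding numbers are monotone.} Fix a real $c\ne0$. The quotient $\dba d/(d-c)$, taken to be zero where $d=c$, has modulus at most $b$. Let $\sigma_c$ be its primitive from Lemma \ref{linear}(b). On $\C\setminus\{0\}$ both $d$ and $\sigma_c$ lie in $W^{1,2}_{loc}$. By Trudinger's inequality, $e^{-\sigma_c}$ lies there in every $L^r_{loc}$ with $r<\infty$. The product rule and Weyl's lemma show that
$$F_c=e^{-\sigma_c}(d-c)$$
is holomorphic in $\C\setminus\{0\}$. It is not identically zero, because $d\in L^4$.

Let $\nu(c,\rho)$ be the winding number of $F_c$ on $|z|=e^\rho$, made right-continuous in $\rho$. It is nondecreasing in $\rho$. On almost every circle, $d$ and $\sigma_c$ are absolutely continuous and $F_c\neq0$. On such a circle $d$ omits $c$, and $\nu(c,\rho)$ is the winding number of $d$ about $c$. In particular $\nu$ is jointly measurable. By Fubini's theorem, for almost every $\rho$ this description holds for almost every $c$.

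For such $\rho$, compute the winding number by counting the signed crossings of the vertical line through $c$. The one-dimensional area formula gives
\begin{equation}\label{nuhat}
\hat\nu(\xi,\rho):=\int_\R e^{i\xi c}\nu(c,\rho)\,dc=-\frac12\int_0^{2\pi}\sgn(v)\,e^{i\xi u}u_\theta\,d\theta ,
\end{equation}
and also $\int|\nu(c,\rho)|\,dc\le\int|u_\theta|\,d\theta$. The mean of the last integral over any unit interval in $\rho$ is at most $C\|\nabla d\|_H$. By monotonicity, $\nu(\cdot,\rho)$ is therefore bounded in $L^1(\R)$. As $\rho\to\pm\infty$ it converges in $L^1(\R)$ to integer-valued functions $\nu_\pm$.

\emph{Step 2: both limits vanish.} For real $\xi\ne0$ put
$$\Pi=e^{i\xi u-|\xi||v|},\qquad \Lambda=\sgn(v)\,(\Pi-e^{i\xi u}).$$
These are Lipschitz functions of $d$. Let $\eta=d_\rho+id_\theta=2\ol z\,\dba d$, so that $u_\rho=v_\theta+\re\eta$ and $v_\rho=-u_\theta+\im\eta$. Then
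\begin{align*}
\Pi_\rho&=\Pi\,\big(i\xi v_\theta+|\xi|\sgn(v)u_\theta\big)+\Pi\,\big(i\xi\re\eta-|\xi|\sgn(v)\im\eta\big),\\
\Lambda_\theta&=i\xi\sgn(v)(\Pi-e^{i\xi u})u_\theta-|\xi|\Pi v_\theta .
\end{align*}
It follows that
$$\Big|\Pi_\rho+i\sgn(\xi)\Lambda_\theta-|\xi|\sgn(v)e^{i\xi u}u_\theta\Big|\le4|\xi|\,|z|\,b\,|v|e^{-|\xi||v|}.$$
Integrate in $\theta$ and over $\rho\in I_L$, where $I_L$ is $[0,L]$ or $[-L,0]$. Since $|\Pi|\le1$, formula \eqref{nuhat} yields
$$\Big|\frac1L\int_{I_L}\hat\nu(\xi,\rho)\,d\rho\Big|\le\frac{2\pi}{|\xi|L}+\frac2L\int_{I_L}\int_0^{2\pi}|z|\,b\,|v|e^{-|\xi||v|}\,d\theta\,d\rho .$$
As $L\to\infty$, the left side tends to $|\hat\nu_\pm(\xi)|$ and the first term on the right tends to zero. We now integrate in $\xi$, using Fatou's lemma and $\int_\R|v|e^{-|\xi||v|}\,d\xi\le2$:
$$\int_\R|\hat\nu_\pm(\xi)|\,d\xi\le\liminf_{L\to\infty}\frac4L\int_{I_L}\int_0^{2\pi}|z|\,b\,d\theta\,d\rho\le C\|b\|_H .$$
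So $\nu_\pm$ agrees almost everywhere with a continuous function that vanishes at infinity. Being integer-valued, it is zero.

\emph{Step 3: the logarithm.} By monotonicity, $\nu(c,\cdot)\equiv0$ for almost every $c$. For these $c$ we have $F_c=e^\varphi$ with $\varphi$ holomorphic in $\C\setminus\{0\}$. Now $\re\varphi\le|d-c|+|\sigma_c|$, and the circular means of $\re\varphi$ are constant. Hence $|\re\varphi|$ has logarithmic growth at $0$ and at $\infty$. Its Fourier coefficients on circles then show that all nonconstant Laurent coefficients of $\varphi$ vanish. Take $\psi_c=\sigma_c+\varphi$.
\end{proof}

\begin{proposition}[Uniqueness of the logarithm]\label{unique}
Let $G\in Z$ and $p=\dba G\in H$. The equation
\begin{equation}\label{logeq}
\dba f=p\,e^{-2i\im f}
\end{equation}
has at most one solution with $f\in L^4$ and $\nabla f\in H$.
\end{proposition}

\begin{proof}
Let $f$ and $f+d$ be two solutions. Then
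$$\dba d=p\,\Theta\im d,\qquad \Theta=-2i\int_0^1e^{-2i\im(f+\tau d)}\,d\tau ,$$
where $|\Theta|\le2$ and $\nabla\Theta\in H$. Apply Lemma \ref{winding} with $b=2|p|$. For almost every real $c$,
$$\dba\psi_c=p\,\Theta\,\Theta_c,\qquad \Theta_c=\frac{\im d}{d-c}=\frac{1-e^{-2i\im\psi_c}}{2i}.$$
Here $|\Theta_c|\le1$ and $\|\nabla\Theta_c\|_H\le C\|p\|_H$. By Lemma \ref{linear}(d) there is $\tilde\psi_c$ with $\dba\tilde\psi_c=\dba\psi_c$ whose $L^4$ norm is bounded independently of $c$.

The entire function $\psi_c-\tilde\psi_c$ has logarithmic growth at infinity, so it is constant. Thus $d-c$ is a constant multiple of $e^{\tilde\psi_c}$. Since $d$ and $\tilde\psi_c$ are both in $L^4$, the constant is $-c$. Therefore
$$\log|1-d/c|=\re\tilde\psi_c$$
stays bounded in $L^4$ as $c\to0$ through admissible values. By Fatou's lemma, $d=0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{space}]
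We have $\|p\|_H=N$. By \eqref{system} and Lemma \ref{linear}(a), the gradients of $f_\pm$, $h$ and $w$ have norm at most $CN$ in $H$. The same holds for $\nabla K$, because
$$|\nabla K|\le C\big(|\nabla h|+|w||\nabla w|\big).$$
Lemma \ref{linear}(d) now gives
\begin{equation}\label{Zb}
\|w\|_Z+\|f_\pm\|_Z\le C(1+N)\|G\|_Z .
\end{equation}
Since $|\dba h|=|p||w|$, Lemma \ref{linear}(a) also gives
\begin{equation}\label{Kb}
\|h\|_Z+\|\nabla h\|_{Z'}+\|\nabla K\|_{Z'}\le CN\|w\|_Z .
\end{equation}
Hence $|I|\le\|G\|_Z\|\dba K\|_{Z'}\le CN(1+N)\|G\|_Z^2$. Together with \eqref{GZ} this proves \eqref{pointwise}.

For the second statement, attach the index $n$ to the objects built from $q_n$ and $k$. By \eqref{GZ} applied to differences, $G_n$ converges in $Z$ to some $G$. The functions $p_n=\dba G_n$ are bounded in $H$. Hence $p=\dba G$ lies in $H$, and $p_n\to p$ weakly in $L^{3/2}_{loc}$.

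The functions $f_{+,n}$ are bounded in $L^4$ by \eqref{Zb}, and their gradients are bounded in $H$. By Rellich's theorem, every subsequence has a further subsequence that converges almost everywhere. Along it, $e^{-2i\im f_{+,n}}$ converges in $L^3_{loc}$, so the limit solves \eqref{logeq}. By Proposition \ref{unique} all these limits coincide. Thus the whole sequence $f_{+,n}$ converges locally in measure. The same holds for $f_{-,n}$, with $-p$ in place of $p$.

Consequently $m_{1,n}$ and $m_{2,n}$ converge locally in measure. The limit of $m_{1,n}$ is nonzero almost everywhere, because $\log|m_{1,n}|=\re h_n$ is bounded in $L^4$. So $K_n$ converges locally in measure, and $|K_n|\le1$. It follows that $\dba K_n$ converges in distributions and, by \eqref{Kb}, weakly in $Z'$. Hence $I_n=-\int G_n\dba K_n$ converges.
\end{proof}

\section{Constructing solutions of infinite mass}

We use the following known facts \cite{Sung,Perry,NRT}; see also \cite{PerryNotes}. The map $\Sc$ is an involution of the Schwartz class. For Schwartz data, the unique Schwartz solution of \eqref{ds} is
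\begin{equation}\label{ist}
q(t)=\Sc\big(e^{2it(k^2+\ol k^2)}\,\Sc q_0\big).
\end{equation}
By \cite{NRT}, this solution map extends continuously from $L^2$ to $C(\R;L^2)$.

Theorem \ref{freq} will control the inner transform in \eqref{ist}. The exponential factor does not change the $H$ norm, so Theorem \ref{space} will control the outer transform in terms of a solution of the linear equation. For $s\in H$ we write that solution as
$$u_s=\sum_{j\in\mathbb Z}u_{s,j},\qquad u_{s,j}(t)=\Fo\big(e^{2it(k^2+\ol k^2)}1_{A_j}s\big).$$
The operator $\Wo$ will act in the space variable. We write $s_n\rightharpoonup s$ when $s_n$ is bounded in $H$ and converges to $s$ weakly in each $L^2(A_j)$.

\begin{lemma}\label{free}
Let $1\le r<4$. The series for $u_s$ converges absolutely in $L^r_{loc}(\R\times\C)$, and
$$\int_{Q_R}|u_s|^r\le C_r\|s\|_H^rR^{4-r},\qquad \int_{Q_R}(\Wo u_s)^{2r}\le C_r\|s\|_H^{2r}R^{4-r}.$$
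If $s_n\rightharpoonup0$, then $u_{s_n}\to0$ in $L^r_{loc}$ and $\Wo u_{s_n}\to0$ in $L^{2r}_{loc}$.
\end{lemma}

\begin{proof}
By scaling and translation we may take $Q_R$ to be the unit cylinder $Q$ centered at the origin. Assume $\|s\|_H\le1$ and write $u_j=u_{s,j}$. Then $\|u_j(t)\|_{L^2}\le1$ and $|u_j|\le C2^j$. By H\"older's inequality,
\begin{equation}\label{tail}
\Big(\int_{|\zeta-z|>a}\frac{|u_j(t,\zeta)|^{4/3}}{|\zeta-z|^{4/3}}\,d\zeta\Big)^{3/4}\le Ca^{-1/2}.
\end{equation}
Taking $a=2^{-j}$ gives $\Wo u_j\le C2^{j/2}$. These pointwise bounds can be summed over $j\le0$.

For $j>0$ we use the Strichartz estimates \cite{GS}
$$\|u_j\|_{L^4(\R\times\C)}+\|u_j\|_{L^8_tL^{8/3}_z}\le C .$$
By the Hardy--Littlewood--Sobolev inequality, $\Wo$ maps $L^{8/3}$ to $L^8$. Hence $\|\Wo u_j\|_{L^8(\R\times\C)}\le C$. We also use the local smoothing estimate \cite{KPV}
$$\|u_j\|_{L^2(\R\times\{|z|<a\})}\le C(2^{-j}a)^{1/2}.$$
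To check it, split $A_j$ into four sets, on each of which one of $\pm\re k$, $\pm\im k$ exceeds $2^{j-1}$. Fix the corresponding space coordinate and apply Plancherel's theorem in time and in the other coordinate.

In particular $\|u_j\|_{L^2(Q)}\le C2^{-j/2}$. Next take $a=2^{j/2}$. Fubini's theorem, \eqref{tail} and the fact that $\langle z\rangle^{-1}\in L^4$ give
$$\|\Wo u_j\|_{L^{4/3}(Q)}\le C\|\langle z\rangle^{-1}u_j\|_{L^{4/3}((-1,1)\times\C)}\le C2^{-j/4}.$$
Interpolating with the global bounds, we find $\varepsilon=\varepsilon(r)>0$ such that
\begin{equation}\label{geom}
\|u_j\|_{L^r(Q)}+\|\Wo u_j\|_{L^{2r}(Q)}\le C2^{-\varepsilon|j|},\qquad j\in\mathbb Z .
\end{equation}
Since $\Wo$ is subadditive, the two estimates of the lemma follow.

If $s_n\rightharpoonup0$, then for each $j$ the functions $u_{s_n,j}$ are uniformly bounded and tend to zero pointwise. By \eqref{tail}, the same is true of $\Wo u_{s_n,j}$. Dominated convergence and \eqref{geom} finish the proof.
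\end{proof}

\begin{proposition}[Passage to the limit]\label{limit}
Let $q_{0,n}$ be Schwartz functions with $q_{0,n}\to q_0$ in $\mathcal S'$ and $s_n=\Sc q_{0,n}\rightharpoonup s$. Then the solutions $q_n$ converge in $\En$ to a global solution with datum $q_0$. It satisfies \eqref{morrey} with a constant that depends only on $r$ and $N=\sup_n\|s_n\|_H$.
\end{proposition}

\begin{proof}
By \eqref{ist} and \eqref{pointwise},
$$|q_n|\le|u_{s_n}|+CN(1+N)(\Wo u_{s_n})^2 .$$
Lemma \ref{free} shows that the $q_n$ satisfy \eqref{morrey} uniformly.

By the same lemma, $u_{s_n}-u_s$ and $\Wo(u_{s_n}-u_s)$ tend to zero locally in measure. Given two subsequences, pass to further subsequences along which both quantities tend to zero almost everywhere, and interlace them. By the second part of Theorem \ref{space}, $q_n(t,z)$ converges almost everywhere along the interlaced sequence. Hence the full sequence $q_n$ is Cauchy locally in measure. By \eqref{morrey} it converges in $L^r_{loc}$ for every $r<4$. Call the limit $q$.

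When $4^j\ge T$, estimate \eqref{morrey} with $r=3$ gives
$$\int_{-T}^T\int_{A_j}|q_n|^3\langle z\rangle^{-3/2}\le C2^{-j/2}.$$
So $q_n\to q$ in $\En$. The nonlinear terms therefore converge in $L^1$ with weight $\langle z\rangle^{-3/2}$, on bounded time intervals. For a Schwartz function $\varphi$ we have
$$\int q_n(t)\varphi=\int q_{0,n}\varphi+i\int_0^t\int\Big(2q_n(\del^2+\dba^2)\varphi+(g_n+\ol{g_n})q_n\varphi\Big).$$
The right side converges locally uniformly in $t$. Its limit defines a representative of $q$ in $C(\R;\mathcal S')$ that solves \eqref{ds} and has $q(0)=q_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\gamma(z)=e^{-|z|^2}$. For $q_0\in B$ define the Schwartz functions
$$T_nq_0=\gamma(\cdot/n)\,\big(\pi^{-1}n^2\gamma(n\,\cdot)*q_0\big).$$
Multiplication by a dilate of $\gamma$ is bounded on $H$. By Lemma \ref{linear}(a), so is convolution with a Gaussian of integral one, uniformly in its width. The Fourier transform exchanges these two operations. Hence both are uniformly bounded on $B$ and on $X$, and so is $T_n$. Moreover $\Fo T_nq_0\to\Fo q_0$ in $L^1_{loc}$ and in $\mathcal S'$.

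(i) By Theorem \ref{freq}, the sequence $\Sc T_nq_0$ is bounded in $H$ in terms of $\|q_0\|_B$. Choose a subsequence that converges weakly on each annulus, and apply Proposition \ref{limit}.

(ii) Let $q_{0,n}$ be Schwartz functions, bounded in $X$, with $\Fo q_{0,n}\to\Fo q_0$ locally in measure. By \eqref{local} and Vitali's theorem,
$$\int|\Fo q_{0,n}-\Fo q_0|^{4/3}\langle\xi\rangle^{-4/3}\,d\xi\to0 .$$
Therefore $q_{0,n}\to q_0$ in $\mathcal S'$, and $\Wo(\Fo q_{0,n}-\Fo q_0)\to0$ in $L^{4/3}_{loc}$. Theorem \ref{space} and the interlacing argument above show that $\Sc q_{0,n}$ converges locally in measure. This sequence is bounded in $H$ by Theorem \ref{freq}, so it converges weakly on each annulus. By Proposition \ref{limit}, the full sequence of solutions converges in $\En$.

Any two such approximating sequences can be interlaced, so the limit depends only on $q_0$. We call it $\Phi q_0$. Since $T_nq_0$ is such a sequence, $\Phi$ is defined on all of $X$, and no other extension can have the stated property. If $q_0\in L^2$, then $T_nq_0\to q_0$ in $L^2$, so $\Phi q_0$ is the solution of \cite{NRT}.

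Now let $q_{0,n}$ be a general sequence as in (ii). The topologies of $\En$ and of local convergence in measure are metrizable. Choose $l_n$ so large that $\Phi T_{l_n}q_{0,n}$ is within $1/n$ of $\Phi q_{0,n}$, and $\Fo T_{l_n}q_{0,n}$ is within $1/n$ of $\Fo q_{0,n}$. Then $T_{l_n}q_{0,n}$ is a Schwartz approximating sequence for $q_0$. Hence $\Phi q_{0,n}\to\Phi q_0$.

(iii) The Bessel functions satisfy $\int_0^\infty J_{|l|}(r)\,dr=1$. It follows that $\Fo$ sends $e^{il\arg z}/|z|$ to a unimodular multiple of $e^{il\arg k}/|k|$. Expanding $\Omega$ in a Fourier series, we see that $\Fo q_\Omega$ is again of the form \eqref{hom}, with an angular part of the same $L^2$ norm. So $q_\Omega\in X$.

Dilations preserve approximating sequences and commute with the Schwartz flow. Hence they commute with $\Phi$, and $(\Phi q_\Omega)_\lambda=\Phi q_\Omega$ for all $\lambda>0$. By continuity in $\mathcal S'$ this identity holds at every time, which gives the stated form with $U_\pm=\Phi q_\Omega(\pm1)$. For almost every time the solution lies in $L^r_{loc}$ for all $r<4$, so the profiles do as well.

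Finally, a datum as in the last assertion can be written as $q_0=q_\Omega-\gamma q_\Omega+\varphi$ with $\varphi\in L^2$. Each term lies in $X$, and the dilates of $q_0$ are bounded in $X$. The dilate of $\gamma q_\Omega$ is $\gamma(\lambda\,\cdot)q_\Omega$, which tends to zero in $L^1$ as $\lambda\to\infty$. The Fourier transform of $\lambda\varphi(\lambda\,\cdot)$ tends to zero in $L^2_{loc}$. Part (ii) now gives $(\Phi q_0)_\lambda\to\Phi q_\Omega$.
\end{proof}

\section{Concluding Remarks}

The solution $\Phi q_0$ inherits any symmetry of its datum that is composed of a dilation and a constant change of phase. In particular, discretely self-similar data in $X$ give discretely self-similar solutions.

The defocusing sign was used in Lemma \ref{quotient}, where it gives $|w|<1$, and in the reduction to the scalar equation \eqref{logeq}. The argument gives no information about large data for the focusing equation.

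Three questions remain open here. For data in $B$ but not in $H$, we obtain a solution only along a subsequence, because Lemma \ref{winding} requires the potential to be locally square integrable away from one point. We have not shown that the solutions stay bounded in $B$; the quantity we control for all time is the $H$ norm of the scattering data. Finally, it would be useful to identify a class of distributional solutions in which $\Phi q_0$ is unique, without reference to approximation.

\begin{thebibliography}{99}
\bibitem{AFR} K. Astala, D. Faraco and K. M. Rogers, On Plancherel's identity for a two-dimensional scattering transform, \emph{Nonlinearity} 28 (2015).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BP} V. Barros and A. Pastor, Infinite-energy solutions for Schr\"odinger-type equations with a nonlocal term, \emph{Adv. Differential Equations} 18 (2013).
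\bibitem{BC} R. Beals and R. R. Coifman, The spectral problem for the Davey--Stewartson and Ishimori hierarchies, in \emph{Nonlinear Evolution Equations: Integrability and Spectral Methods}, Manchester University Press, 1988.
\bibitem{Brown} R. M. Brown, Estimates for the scattering map associated with a two-dimensional first-order system, \emph{J. Nonlinear Sci.} 11 (2001).
\bibitem{BOP} R. M. Brown, K. A. Ott and P. A. Perry, Action of a scattering map on weighted Sobolev spaces in the plane, \emph{J. Funct. Anal.} 271 (2016).
\bibitem{BU} R. M. Brown and G. Uhlmann, Uniqueness in the inverse conductivity problem for nonsmooth conductivities in two dimensions, \emph{Comm. Partial Differential Equations} 22 (1997).
\bibitem{CW} T. Cazenave and F. B. Weissler, Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations, \emph{Math. Z.} 228 (1998).
\bibitem{FA} A. S. Fokas and M. J. Ablowitz, On the inverse scattering transform of multidimensional nonlinear equations related to first-order systems in the plane, \emph{J. Math. Phys.} 25 (1984).
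\bibitem{GS} J.-M. Ghidaglia and J.-C. Saut, On the initial value problem for the Davey--Stewartson systems, \emph{Nonlinearity} 3 (1990).
\bibitem{JS} H. Jia and V. \v{S}ver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier--Stokes equations and forward self-similar solutions, \emph{Invent. Math.} 196 (2014).
\bibitem{KW} O. Kavian and F. B. Weissler, Self-similar solutions of the pseudo-conformally invariant nonlinear Schr\"odinger equation, \emph{Michigan Math. J.} 41 (1994).
\bibitem{Kellogg} C. N. Kellogg, An extension of the Hausdorff--Young theorem, \emph{Michigan Math. J.} 18 (1971).
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Oscillatory integrals and regularity of dispersive equations, \emph{Indiana Univ. Math. J.} 40 (1991).
\bibitem{NRT} A. Nachman, I. Regev and D. Tataru, A nonlinear Plancherel theorem with applications to global well-posedness for the defocusing Davey--Stewartson equation and to the inverse boundary value problem of Calder\'on, \emph{Invent. Math.} 220 (2020).
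\bibitem{Perry} P. A. Perry, Global well-posedness and long-time asymptotics for the defocussing Davey--Stewartson II equation in $H^{1,1}(\C)$, \emph{J. Spectr. Theory} 6 (2016).
\bibitem{PerryNotes} P. A. Perry, Inverse scattering and global well-posedness in one and two space dimensions, arXiv:1902.01009.
\bibitem{Planchon} F. Planchon, Dispersive estimates and the 2D cubic NLS equation, \emph{J. Anal. Math.} 86 (2002).
\bibitem{Sung} L.-Y. Sung, An inverse scattering transform for the Davey--Stewartson II equations, I--III, \emph{J. Math. Anal. Appl.} 183 (1994).
\bibitem{Tamasan} A. Tamasan, On the scattering method for the $\dba$-equation and reconstruction of convection coefficients, \emph{Inverse Problems} 20 (2004).
\bibitem{Vekua} I. N. Vekua, \emph{Generalized Analytic Functions}, Pergamon Press, 1962.
\end{thebibliography}

\end{document}
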